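# The Toda conjecture for Fano orbifold lines: a lattice of q-characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Fano orbifold line $\mathbb P^1_{a_1,a_2,a_3}$ we construct an explicit bihamiltonian lattice hierarchy from the fundamental q-characters of the associated ADE diagram. We prove that it is the Dubrovin–Zhang hierarchy of the orbifold, including the flows given by descendants of the unit. We also prove that the Gromov–Witten partition function $\tau$ enters through the Toda formula $e^u=\tau(x+\varepsilon)\tau(x-\varepsilon)/\tau(x)^2$. The construction uses Marshall's device of tuning a free function in a lattice Poisson bracket until the bracket is linear in one field.

## 1. Introduction

### 1.1 The problem and previous results

Let $\mathcal X=\mathbb P^1_{a_1,a_2,a_3}$, where $a_m\ge1$ and $\chi:=\sum_m 1/a_m-1>0$. The star-shaped graph with a central node $o$ and legs of $a_m-1$ nodes is then a Dynkin diagram of type A, D or E.

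General theory shows that the Gromov–Witten (GW) potential of $\mathcal X$ solves a bihamiltonian hierarchy, the Dubrovin–Zhang (DZ) hierarchy [DZ2, BPS, LWZ]. That hierarchy is defined genus by genus from the potential itself. The analogue of the Toda conjecture asks for an explicit description of it. The best previous results are as follows.

* **$\mathbb P^1$.** It is the extended Toda hierarchy [Ge, OP, DZ3].
* **Type A.** The GW theory is governed by the extended bigraded Toda hierarchy [Ca, MT, CL]. Its central invariants are $1/24$; a proof is given in [LQW], where the result is credited to Carlet, Dubrovin and Zhang.
* **All types.** Milanov, Shen and Tseng [MST] found Hirota equations in which the descendants of the unit are only parameters. They left for later both the extension to those flows and the comparison with the DZ hierarchy. Milanov [Mi] recently obtained equations of the same kind for elliptic orbifold lines.
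* **Type D.** Cheng and Milanov [CM] obtained the extension, in Hirota and Lax form. They describe the Fano case as "still unfinished".
* **Genus zero.** Brini and van Gemst [BG] described the dispersionless bihamiltonian hierarchies in all types.

To my knowledge, no explicit dispersive bihamiltonian structure was known in types D and E, and no explicit form of the full hierarchy was known in type E. We give both, by a construction that is uniform in the type.

### 1.2 The lattice

Put
$$\partial=\partial_x,\quad D=e^{\varepsilon\partial/2},\quad f^{[r]}=D^rf,\quad \Delta=\frac{D-D^{-1}}{\varepsilon},\quad S=\frac{\Delta}{\partial}=1+O(\varepsilon^2).$$
Rational functions of $D$ that are regular at $D=1$ are expanded in $\varepsilon\partial$. Let $C(D)$ be the Cartan matrix with each diagonal entry $2$ replaced by $D+D^{-1}$, and let $\tilde C=C(D)^{-1}$.

Take a field $Y_j=e^{y_j}$ for each node $j$, and one more field $Q=e^u$. Set
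$$N_j=Q^{\delta_{jo}}\prod_{i\sim j}Y_i,\qquad A_j=Y_j^{[1]}Y_j^{[-1]}/N_j .$$
For $Q=1$, the q-character of the $j$-th fundamental module of the quantum affine algebra has the form $T_j^0=Y_jf_j$. Here $f_j$ is a polynomial in the $1/A_k^{[r]}$ with constant term $1$, computed by a finite algorithm [FR2, FM]. Define
$$T_j=Y_jf_j,$$
with the same polynomial $f_j$ but with $Q$ present in $A_o$. Let $\mathcal T$ be the ring of polynomials in the shifts of $Q$ and of the $T_j$.

We write $\{f,g\}$ for the operator whose kernel is $\{f(x),g(x')\}$. For any even series $\varphi$ in $\varepsilon\partial$, the constant operators
$$\{\log A_i,\log A_j\}=-\Delta\, C_{ij}(D),\qquad \{u,\log A_j\}=0,\qquad \{u,u\}=\Delta\varphi \tag{1}$$
define a Poisson bracket. Since $y_j=\sum_k\tilde C_{jk}\log A_k+\tilde C_{jo}u$, we have
$$\{y_i,\log A_j\}=-\delta_{ij}\Delta,\quad \{u,y_j\}=\Delta\varphi\tilde C_{jo},\quad \{y_i,y_j\}=\Delta(\varphi\tilde C_{io}\tilde C_{jo}-\tilde C_{ij}). \tag{2}$$
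We choose $\varphi$ so that $\{y_o,y_o\}=0$. With $[n]=(D^n-D^{-n})/(D-D^{-1})$, this means
$$\varphi=\frac1{\tilde C_{oo}}=[2]-\sum_{m=1}^3\frac{[a_m-1]}{[a_m]}.$$
Then
$$\{y_o,y_j\}=0\ \text{ for all } j,\qquad \{u,y_o\}=\Delta. \tag{3}$$
For the node $j$ at distance $p$ from $o$ on leg $m$, we have $\varphi\tilde C_{jo}=[a_m-p]/[a_m]$. Its value at $D=1$ is $d_j:=1-p/a_m$, while $\varphi(1)=\chi$. Thus $d_o=1$, and $0<d_j<1$ for $j\neq o$.

### 1.3 The theorem

Let $\phi_\alpha$ be the standard basis of the Chen–Ruan cohomology of $\mathcal X$. It consists of the unit $\mathbf 1$, the class $\omega$ of an ordinary point, and the twisted classes. Write $|\alpha|\in[0,1]$ for the complex degree and $\eta$ for the Poincaré pairing.

Let $F=\log\tau=\sum_g\varepsilon^{2g-2}F_g(t^{\alpha,p})$ be the descendant potential, and put
$$x=t^{\mathbf 1,0},\qquad w^\alpha=\varepsilon^2\eta^{\alpha\beta}\frac{\partial^2F}{\partial x\,\partial t^{\beta,0}}.$$
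The Novikov parameter is given a nonzero numerical value, specified after Fact 2. This loses nothing, because changing that value amounts to translating $t^{\omega,0}$. Let $\theta_{\alpha,p}(v)$ be $\partial^2F_0/\partial x\,\partial t^{\alpha,p}$ evaluated at $t^{\beta,0}=v^\beta$, with all other times zero.

For a pair of Poisson operators $P_1,P_2$, consider functionals
$$H_{\alpha,p}=\int\big(\theta_{\alpha,p+1}+O(\varepsilon)\big)dx\qquad(p\ge-1)$$
and flows $Z_{\alpha,p}=P_1\delta H_{\alpha,p}$. The standard recursion is
$$Z_{\alpha,-1}=0,\qquad Z_{\mathbf 1,0}=\partial,\qquad (p+|\alpha|)Z_{\alpha,p}+\chi\,\delta_{\alpha\mathbf 1}Z_{\omega,p-1}=P_2\,\delta H_{\alpha,p-1}\quad(p\ge0). \tag{4}$$

**Theorem.** *Let $\mathcal X$ be any Fano orbifold line. Let $P_2$ be the bracket (1) written in the variables $(T_j,u)$.*

**(A)** *Replacing $T_o$ by $T_o+\lambda$ turns $P_2$ into $P_2+\lambda P_1$, where $\varepsilon P_1$ is a matrix of finite difference operators with coefficients in $\mathcal T$. The pair $(P_1,P_2)$ is a bihamiltonian structure, even in $\varepsilon$. It deforms the hydrodynamic pencil of the quantum cohomology of $\mathcal X$, and all its central invariants equal $1/24$.*

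**(B)** *There is a unique Miura transformation $T_j=T_j(w)+O(\varepsilon^2)$, $u=w^\omega+O(\varepsilon^2)$ taking the DZ pencil of $\mathcal X$ to $(P_1,P_2)$. Here $T_j(w)$ is the genus zero change of coordinates. The coefficients of the transformation are polynomials in $e^{w^\omega}$, the $w^\alpha$ and their derivatives. The recursion (4) for $(P_1,P_2)$ has a unique solution, and the GW potential satisfies*
$$\frac{\partial(T,u)}{\partial t^{\alpha,p}}=P_1\,\delta H_{\alpha,p}\qquad\text{for all }\alpha\text{ and all }p\ge0 .$$

**(C)** *The Hamiltonians $H_{\omega,p}$ have densities in $\mathcal T$, given by formula (10) below. So the stationary flows are polynomial differential-difference equations.*

**(D)** *The lattice fields and the GW potential are related by*
$$e^{u}=\frac{\tau(x+\varepsilon)\,\tau(x-\varepsilon)}{\tau(x)^2},\qquad \varepsilon\,(D-D^{-1})\frac{\partial F}{\partial t^{\alpha,p}}=\frac{\delta H_{\alpha,p}}{\delta T_o}.$$
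*In particular, the inverse of the transformation in (B) is $\eta_{\alpha\beta}w^\beta=S^{-1}\,\delta H_{\alpha,0}/\delta T_o$.*

We do not construct a Lax operator, and we do not compare the hierarchy with the Hirota equations of [MST, CM].

### 1.4 Sources of the method

Marshall [Ma] studies Poisson brackets on scalar difference operators. His brackets depend on a free function, which the projectively invariant variables do not see. He chooses that function so that the bracket is linear in one coefficient, and translating this coefficient gives a pencil. We follow this plan, with the $A_j$ as the invariant variables. Marshall works in type A. He suggests looking at other root systems, but does not consider GW theory.

The first formula in (1) is the Frenkel–Reshetikhin bracket, and Lemma 1 and the closure argument in Proposition 2 adapt arguments from [FR1, FR2, FM]. Characters twisted by a function such as $Q$ appear in [NPS]. The degree count behind linearity is that of [DZ1]. Recognising a DZ hierarchy by its central invariants is the strategy of Dubrovin, Liu and Zhang. It gives only an unspecified local Miura transformation, which Sections 5–8 make global and explicit.

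## 2. Conventions and cited results

For a ring $R$ of functions of $v$, let $\mathcal A(R)=R[v_1,v_2,\dots]$, where $v_r=\partial^rv$ has *order* $r$. In densities and Miura transformations, the coefficient of $\varepsilon^m$ has order $m$. In flows and Poisson operators it has order $m+1$.

We also use a *degree*, with $\deg Y_j=d_j$ and $\deg Q=\chi$, which is unchanged by shifts and derivatives. Then $\deg A_j=0$ and $\deg T_j=d_j$. The grading is generated by
$$E=\sum_j d_jT_j\,\partial_{T_j}+\chi\,\partial_u .$$

Put $B_k=Y_k(1+1/A_k^{[1]})$. Let $K_k$ be the ring generated by the shifts of $B_k$, $Q^{\pm1}$ and $Y_j^{\pm1}$ for $j\ne k$.

**Fact 1** ([FR2]; [FM, §§4–5 and Prop. 6.18]). Set $Q=1$. Then $T_j^0\in K_k$ for all $k$. At $\varepsilon=0$, $T_j^0$ is a Weyl-invariant character whose highest weight is the fundamental weight $\varpi_j$. Moreover, $T_j^0$ is invariant under the substitution $Y_k^{[r]}\mapsto 1/Y_{k^*}^{[h-r]}$. Here $h$ is the Coxeter number and $*$ is the diagram automorphism $-w_0$.

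The last statement is Proposition 6.18 of [FM], followed by a shift and by $*$.

At $\varepsilon=0$ the bracket (1) is $g\,\partial$ for a constant contravariant metric $g$. Let $M$ be the affine space with coordinates $T_j|_{\varepsilon=0}$ and $u$.

**Fact 2** ([DZ1]; [MT, Ro]; see also [IST, ST]). The space $M$ is a generically semisimple Frobenius manifold. Its Euler field is $E$, its intersection form is proportional to $g$, and its unit $e$ is proportional to $\partial/\partial T_o$. Its flat coordinates are $u$ and homogeneous polynomials which, together with $Q$, generate $\mathbb C[T,Q]$. It is isomorphic to the quantum cohomology of $\mathcal X$.

The paper [DZ1] uses orbit sums instead of our characters. The two systems differ by a homogeneous triangular substitution, which preserves $\partial/\partial T_o$.

We now normalise this isomorphism. The flow of $E$ preserves $g$ and rescales $\partial/\partial T_o$, so we may assume $e=\partial/\partial T_o$. Suppose the intersection form is $cg$, so that $\eta^{-1}=c\,\mathcal L_eg$. By (1) and (2), $g(du,\cdot)=E$, and hence $\eta(e,\cdot)=du/c$. In quantum cohomology $\eta(e,\cdot)=dv^\omega$ and $Ev^\omega=\chi$. Therefore $c=1$ and $u-v^\omega$ is constant. We choose the Novikov parameter so that $u=v^\omega$.

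Put $R=\mathbb C[v,e^{v^\omega}]$. Fix a small ball $U\subset M$ on which the canonical coordinates $\lambda_i$ are distinct and nonzero.

**Fact 3** ([DZ2, Te, BPS, LWZ]). Over $U$, each $\varepsilon^2\partial^2F/\partial t^{\alpha,p}\partial t^{\beta,p'}$ is a series $\Omega_{\alpha,p;\beta,p'}$ in $\varepsilon^2$ whose coefficients are differential polynomials in $w$. The DZ pencil $(\Pi_1,\Pi_2)$ is a differential-polynomial deformation of the hydrodynamic pencil of $M$. It is even in $\varepsilon$, has central invariants $1/24$, and satisfies $\mathcal L_E\Pi_1=-\Pi_1$ and $\mathcal L_E\Pi_2=0$. The functionals $\int\Omega_{\mathbf 1,0;\alpha,p+1}\,dx$ solve (4) for this pencil, with $Z_{\alpha,p}=\partial/\partial t^{\alpha,p}$.

**Fact 4** ([LZ, DLZ]; see also [CKS]). For a deformation of a semisimple pencil, let $g_a,\Gamma_a,\Theta_a$ be the tensors multiplying $\partial,\ \varepsilon\partial^2,\ \varepsilon^2\partial^3$ in the $a$-th operator. In canonical coordinates, $g_1^{ij}=\kappa_i\delta_{ij}$ and $g_2^{ij}=\lambda_i\kappa_i\delta_{ij}$. The central invariants
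$$c_i=\frac1{3\kappa_i^2}\Big(\Theta_2^{ii}-\lambda_i\Theta_1^{ii}+\sum_{k\ne i}\frac{(\Gamma_2^{ki}-\lambda_i\Gamma_1^{ki})^2}{(\lambda_k-\lambda_i)\kappa_k}\Big) \tag{5}$$
are Miura invariant. Two even deformations over $U$ with the same central invariants are related by a Miura transformation $\mathrm{id}+O(\varepsilon^2)$.

As usual for Frobenius manifolds, we use Fact 4 with holomorphic coefficients.

**Fact 5** (the $\lambda_g$ theorem [FP]). For $n\geq1$,
$$\int_{\overline{\mathcal M}_{g,n}}\lambda_g\prod_i\psi_i^{k_i}=\binom{2g-3+n}{k_1,\dots,k_n}b_g,\qquad \sum_g b_gz^{2g}=\frac{z/2}{\sin(z/2)}.$$

## 3. The pencil

Let $\mathcal Y$ be the ring of polynomials in the shifts of $Q$ and $Y_j^{\pm1}$. Put $L_j=T_j|_{Q=0}$.

**Lemma 1.**

1. *$T_j\in K_k$ for all $j,k$.*
2. *An element of $\mathcal Y$ lying in every $K_k$ belongs to $\mathcal T$.*
3. *$L_o=Y_o$. An element of $\mathcal Y$ lying in $K_k$ for all $k\ne o$ is a polynomial in the shifts of $Q$, $Y_o^{\pm1}$ and the $L_j$ with $j\neq o$.*

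*Proof.* Call a monomial in the generators of $K_k$ a *block*. Its *head* $m$ is obtained by replacing $B_k$ with $Y_k$. The block equals
$$m\prod_r\big(1+1/A_k^{[r+1]}\big)^{n_r},$$
where $n_r\ge0$ is the exponent of $Y_k^{[r]}$ in $m$. Let $\langle A\rangle$ be the multiplicative group generated by the shifts of the $A_i$. All monomials of a block lie in $m\langle A\rangle$.

(1) By Fact 1, $T_j^0$ is a linear combination of blocks, and we may keep only those with heads in $Y_j\langle A\rangle$. Dividing by $Y_j$ gives an identity in the algebraically independent variables $A_i^{[r]}$. It remains true when $Q$ is restored, and the exponents $n_r$ do not change. So $T_j$ is also a combination of blocks with heads in $Y_j\langle A\rangle$.

(2), (3) Give $Y_j^{[r]}$ the weight $\varpi_j$ and $Q$ the weight $0$. Then the weight of $A_k$ is the simple root $\gamma_k$. Let $J$ be the set of all nodes in case (2), and of all nodes except $o$ in case (3). Order weights using the $\gamma_k$ with $k\in J$. For $k\ne o$ we have $L_j\in K_k$, because $A_k$ does not involve $Q$.

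Let $0\neq f\in\mathcal Y\cap\bigcap_{k\in J}K_k$, and let $\mu$ be a maximal weight of $f$. Fix $k\in J$ and expand $f$ in blocks. Distinct blocks have distinct heads. So the highest heads with weight in $\mu+\mathbb Z\gamma_k$ cannot cancel, and they are exactly the monomials of $f$ of weight $\mu$. These monomials therefore contain no negative power of any $Y_k^{[r]}$ with $k\in J$.

Each of them is thus the highest monomial of a product of the stated generators. Subtracting these products removes $\mu$ and creates only lower weights. The process stops, because only finitely many $J$-dominant weights lie below a given weight.

Finally, suppose $L_o-Y_o\ne0$. A maximal weight of it has the form $\varpi_o-\beta$, where $\beta\neq0$ is a sum of roots $\gamma_k$ with $k\ne o$. It is dominant for these $k$. This contradicts $(\varpi_o-\beta,\beta)=-(\beta,\beta)<0$. ∎

Comparing highest monomials also shows that the shifts of $Q$ and the $T_j$ are algebraically independent. So are the shifts of the $L_j$.

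**Proposition 2.** *There are elements $c_{ijr}\in\mathcal T$ of degree $d_i+d_j$, almost all zero, such that*
$$\begin{gathered}\{u,u\}=\Delta\varphi,\qquad \{u,T_j\}=\Delta\varphi\tilde C_{jo}\circ T_j,\\ \{T_i,T_j\}=T_i\circ\{y_i,y_j\}\circ T_j+\frac1\varepsilon\sum_r c_{ijr}D^r .\end{gathered} \tag{6}$$
*This operator $P_2$ is even in $\varepsilon$, and it is affine in the shifts of $T_o$.*

*Proof.* The second formula holds because $\{u,\log A_k\}=0$. For monomials we have $\{m,m'\}=m\circ\{\log m,\log m'\}\circ m'$. If $m\in Y_i\langle A\rangle$ and $m'\in Y_j\langle A\rangle$, then (1) and (2) give
$$\{\log m,\log m'\}-\{y_i,y_j\}\in\varepsilon^{-1}\mathbb C[D^{\pm1}]. \tag{7}$$
This proves the third formula with $c_{ijr}\in\mathcal Y$ of degree $d_i+d_j$.

Now write $B_k=m_1+m_2$, where $m_1=Y_k$ and $m_2=N_k^{[1]}/Y_k^{[2]}$. Then $\log m_2=y_k-D\log A_k$. By (1) and (2), the difference $\{\log m_a,\log m_b\}-\{y_k,y_k\}$ is $0$ for $a=b$. It is $\Delta D^{-1}$ for $(a,b)=(1,2)$, and $\Delta D$ for $(a,b)=(2,1)$. Hence
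$$\{B_k,B_k\}=B_k\circ\{y_k,y_k\}\circ B_k+\varepsilon^{-1}\big(N_k^{[1]}D^2-N_k^{[-1]}D^{-2}\big). \tag{8}$$
Also $\{B_k,y_j\}=B_k\{y_k,y_j\}$ for $j\ne k$, and $\{B_k,u\}=B_k\{y_k,u\}$.

Let $\mathsf M,\mathsf M'$ be blocks with heads $m,m'$. By the Leibniz rule,
$$\varepsilon\big(\{\mathsf M,\mathsf M'\}-\mathsf M\circ\{\log m,\log m'\}\circ \mathsf M'\big)$$
is a finite difference operator with coefficients in $K_k$. Expand $T_i$ and $T_j$ in blocks and use (7). We get $c_{ijr}\in K_k$ for every $k$, so $c_{ijr}\in\mathcal T$ by Lemma 1.

*Linearity.* By (3), the term $T_i\circ\{y_i,y_j\}\circ T_j$ never involves $T_o$. By degree, a monomial with two factors $T_o^{[r]}$ can occur only in $\{T_o,T_o\}$, and only with no further factor. It would therefore survive at $Q=0$. But at $Q=0$ we have $\{T_o,T_o\}=\{Y_o,Y_o\}=0$.

*Evenness.* Put $y^0=\tilde C\log A$. Then
$$\{y^0,y^0\}=-\Delta\tilde C,\qquad\{y^0,u\}=0,\qquad T_j=e^{\tilde C_{jo}u}\,T_j^0(e^{y^0}).$$
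The change $\varepsilon\mapsto-\varepsilon$ fixes the bracket of $(y^0,u)$ and the exponential factor. It reverses the shifts in $T_j^0$. By Fact 1, this reversal is undone by the substitution $y_k^0\mapsto-D^hy^0_{k^*}$, which is a Poisson map. So $P_2$ is unchanged. ∎

The map $(y,u)\mapsto(T,u)$ is an invertible Miura transformation near a generic point, so $P_2$ is Poisson. Its translate $P_2+\lambda P_1$ is Poisson for every $\lambda$. Thus $P_1=\mathcal L_eP_2$ is Poisson and compatible with $P_2$.

By (3) and (6), $\varepsilon P_1$ is a finite difference operator over $\mathcal T$, and
$$\{u,T_j\}_1=\delta_{jo}\Delta,\qquad\{u,u\}_1=0. \tag{9}$$
The leading metrics of $P_2$ and $P_1$ are $g$ and $\mathcal L_eg=\eta^{-1}$. Since $E$ acts on $(y,u)$ by translations, $\mathcal L_EP_2=0$ and $\mathcal L_EP_1=-P_1$.

## 4. The central invariants

We move a general point to a mirror of the Weyl group, where the computation has rank one.

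**Proposition 3.** *All central invariants of $(P_1,P_2)$ equal $1/24$.*

*Proof.* **Reduction to a mirror.** Translation by $\lambda$ along $e$ adds $\lambda P_1$ to $P_2$ and adds $\lambda$ to every $\lambda_i$. So (5) is constant along $e$. Given a point with distinct canonical coordinates, we may therefore assume $\lambda_i=0$. Then $\det g=0$ at that point.

At $\varepsilon=0$ the map $(y,u)\mapsto(T,u)$ is onto $M$. By the classical formula for the Jacobian of fundamental invariants, its Jacobian is
$$\prod_jY_j\prod_{\gamma>0}(1-e^{-\gamma}),\qquad\text{where } e^{\gamma_k}=A_k .$$
Since $g$ is nondegenerate in the coordinates $(y,u)$, a preimage of our point lies on a mirror $e^\gamma=1$.

Points on two mirrors form a set of codimension two, and a generic line parallel to $e$ misses its image. By continuity we may assume that the preimage lies on only one mirror. After applying the Weyl group to $y^0$, this mirror is $A_k=1$ for some node $k$.

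**Splitting.** Put
$$z=(D+D^{-1})^{-1}\log A_k,\qquad s=e^{z}+e^{-z^{[2]}} .$$
By (1) and (2), $z$ commutes with $u$ and with every $y_j$, $j\ne k$. Moreover
$$B_k=s\,\exp\big((D+D^{-1})^{-1}\log N_k\big).$$
By Lemma 1(1), the fields $(T,u)$ are series of differential polynomials in the variables $s$, $(y_j)_{j\neq k}$, $u$.

At $\varepsilon=0$ we have $ds/dz=e^z(1-A_k^{-1})$. This cancels the only vanishing factor of the Jacobian. So the passage from $(s,(y_j)_{j\ne k},u)$ to $(T,u)$ is an invertible Miura transformation near our point, and we may evaluate (5) in the new variables. At our point $s=s_0=\pm2$.

In these variables $P_2$ is the direct sum of an even constant operator and of $\{s,s\}$. The calculation that gave (8) now gives the lattice Virasoro bracket
$$\{s,s\}=\frac1\varepsilon\Big(D^2-D^{-2}-s\,\frac{D-D^{-1}}{D+D^{-1}}\,s\Big)=2\partial+\frac{\varepsilon^2}3\partial^3-s\Big(\frac\partial2-\frac{\varepsilon^2\partial^3}{24}\Big)s+O(\varepsilon^4).$$
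Thus
$$\Gamma_2=0,\qquad g_2(ds,\cdot)=\Big(2-\frac{s^2}2\Big)\partial_s,\qquad \Theta_2^{ss}=\frac13+\frac{s^2}{24}.$$

**Evaluation.** The metric $g_2$ degenerates on $s=s_0$, and the other canonical coordinates are nonzero near our point. Hence $\lambda_i=b\,(s-s_0)$ for some function $b$, and $b\neq0$ because $d\lambda_i\neq0$. Then
$$\lambda_i\kappa_i=g_2(d\lambda_i,d\lambda_i)=-s_0b^2(s-s_0)+O\big((s-s_0)^2\big).$$
So at our point $\kappa_i=-s_0b$ and $\Theta_2^{ii}=b^2/2$. All terms of (5) involving $\Gamma_1$ or $\Theta_1$ vanish, since $\lambda_i=0$. Therefore
$$c_i=\frac{b^2/2}{3\cdot4b^2}=\frac1{24}.\qquad∎$$

This completes the proof of (A).

## 5. A rigidity lemma

Let $*$ denote the quantum product. Put $\xi_{\alpha,p}=\operatorname{grad}_\eta\theta_{\alpha,p}$, with $\xi_{\alpha,p}=0$ for $p<0$. The structure constants and the $\theta_{\alpha,p}$ lie in $R$, by the dimension constraint and the divisor equation (see the proof of Lemma 5). The dispersionless flows are $Z^0_{\alpha,p}=\partial\xi_{\alpha,p+1}$, and the genus zero recursion relations give
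$$\xi_{\alpha,0}=\phi_\alpha,\qquad \frac{\partial\xi_{\alpha,p}}{\partial v^\beta}=\phi_\beta*\xi_{\alpha,p-1}.$$

**Lemma 4.** *Let $X$ be an evolutionary vector field whose components lie in $\mathcal A(\mathcal O(U))$ and have order $m\ge2$. If all commutators $[Z^0_{\alpha,p},X]$ have components in $\mathcal A(R)$, then so does $X$. If they all vanish, then $X=0$.*

*Proof.* Write $\equiv$ for congruence modulo $\mathcal A(R)$ in the first case, and for equality in the second. Congruences may be multiplied by elements of $\mathcal A(R)$.

Let $W$ be the matrix of multiplication by $v_1=\partial v$. Its determinant is monic as a polynomial in $v_1^{\mathbf 1}$. A monic polynomial is not a zero divisor on polynomials with coefficients in any module, in particular in $\mathcal O(U)/R$. Multiplying by the adjugate matrix, we may therefore cancel $W$ from congruences.

Let $X_n$ be the Jacobian matrix $\partial X/\partial v_n$. Then
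$$[Z^0_{\alpha,p},X]=\sum_{n\ge0}X_n\,\partial^n(W\xi_{\alpha,p})-\partial(X*\xi_{\alpha,p}).$$
Using $\partial\xi_{\alpha,p}=W\xi_{\alpha,p-1}$, write the right side as $\sum_{n\ge0}\mathsf B_n\,\xi_{\alpha,p-n}$, with matrices $\mathsf B_n$ independent of $\alpha$ and $p$. The vectors $\xi_{\alpha,0}$ form a constant basis, so induction on $p$ gives $\mathsf B_p\equiv0$ for all $p$.

For $n\ge1$ we have
$$\mathsf B_n=X_nW^{n+1}-\delta_{n1}(X*)\,W+\sum_{n'>n}X_{n'}\cdot\big(\text{a matrix over }\mathcal A(R)\big).$$
Descending induction gives $X_n\equiv0$ for $n\ge2$, and then $X_1W\equiv(X*)$. Applying this to the unit vector gives $X_1v_1\equiv X$. Euler's identity now yields
$$mX=\sum_n nX_nv_n\equiv X .$$
Since $m\neq1$, we conclude $X\equiv0$. ∎

## 6. Identification with the DZ hierarchy

**Lemma 5.** *The coefficients of every $\Omega_{\alpha,p;\beta,p'}$ lie in $\mathcal A(R)$. With $\zeta=Sw^{\mathbf 1}$,*
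$$\Omega_{\mathbf 1,0;\omega,p}\equiv S^{-1}\frac{\zeta^{p+1}}{(p+1)!}\pmod{e^{w^\omega}}.$$

*Proof.* Let $\mathcal B$ be the ring of power series in $\varepsilon$ and the $t^{\alpha,p}$, $p\ge1$, with coefficients in $R$. The coefficients are regarded as functions of the $t^{\alpha,0}$.

A nonzero invariant of genus $g$ and degree $d$ satisfies
$$\sum_i(p_i+|\alpha_i|-1)=2g-2+\chi d .$$
Fix $g$ and the insertions with $p_i\ge1$. Since $\chi>0$, this bounds both $d$ and the number of primary insertions other than $\omega$. The divisor equation then gives $\varepsilon^2F\in\mathcal B$. Its degree $d$ part is divisible by $e^{dt^{\omega,0}}$.

Give $t^{\alpha,p}$ height $p$. The operator $\mathcal N=\sum t^{\alpha,p+1}\partial/\partial t^{\alpha,p}$ raises height by one. The string equation gives $w^\alpha=t^{\alpha,0}+(\text{height}\ge1)$ and $\partial w=\mathbf 1+\mathcal Nw$. Hence
$$\partial^pw^\alpha-\delta_{p1}\delta^{\alpha}_{\mathbf 1}=\mathcal N^pw^\alpha=t^{\alpha,p}+(\text{height}>p).$$
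Substituting these series for the $t^{\alpha,p}$ is therefore an automorphism of $\mathcal B$. It preserves the ideal generated by $e^{t^{\omega,0}}$. It is also an automorphism when $R$ is replaced by $\mathcal O(U)$.

By Fact 3, $\Omega$, expanded around $w_1=\mathbf 1$, is the preimage of a second derivative of $\varepsilon^2F$ under this automorphism. So its coefficients lie in $R$.

It remains to check the congruence on the degree zero part of $F$. An insertion of $\omega$ forces a degree zero map to hit a chosen ordinary point. The invariant vanishes unless all other insertions are descendants of $\mathbf 1$, and then the virtual class contributes $(-1)^g\lambda_g$.

Let $G(t^{\mathbf 1,0},t^{\mathbf 1,1},\dots)$ be the genus zero potential of a point. The multinomial coefficient in Fact 5 is the genus zero $\psi$-integral with $2g$ extra marked points. So in degree zero
$$\varepsilon^2\frac{\partial F}{\partial t^{\omega,p}}=\sum_g(-1)^gb_g(\varepsilon\partial)^{2g}\frac{\partial G}{\partial t^{\mathbf 1,p}}=S^{-1}\frac{\partial G}{\partial t^{\mathbf 1,p}} .$$
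Apply $\partial$ and use the standard identity $\partial\,(\partial G/\partial t^{\mathbf 1,p})=(\partial^2G)^{p+1}/(p+1)!$. The case $p=0$ gives $\zeta\equiv\partial^2G$, and the general case gives the claim. ∎

**Lemma 6.** *For $(P_1,P_2)$, the recursion (4) has at most one solution over $U$. For such a solution, all $\delta H_{\alpha,p}$ and $Z_{\alpha,p}$ have coefficients in $\mathcal A(R)$.*

*Proof.* Work in the flat coordinates $v(T,u)$. Both operators have coefficients in $\mathcal A(R)$, and $P_1=\eta^{-1}\partial+O(\varepsilon^2)$.

If $f$ has positive order and $\partial f\in\mathcal A(R)$, then $f\in\mathcal A(R)$. Otherwise, take the highest $n$ such that $v_n$ occurs in $f$ modulo $\mathcal A(R)$. Then $v_{n+1}$ occurs in $\partial f$ modulo $\mathcal A(R)$, a contradiction. In the same way, $\partial f=0$ implies $f=0$.

Solving $P_1\delta H=Z$ order by order in $\varepsilon$, we see that $Z$ and the leading term of $H$ determine $H$. We also see that $\delta H$ has coefficients in $\mathcal A(R)$ if $Z$ does.

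Now induct on $p$ in (4), first for $\alpha\ne\mathbf 1$ and then for $\alpha=\mathbf 1$. The factor $p+|\alpha|$ vanishes only for the flow $Z_{\mathbf 1,0}$, which is prescribed. ∎

**Proof of (B).** By (A) and Facts 3 and 4, there is a Miura transformation $\Phi=\mathrm{id}+O(\varepsilon^2)$ over $U$, in flat coordinates, taking $(\Pi_1,\Pi_2)$ to $(P_1,P_2)$. Any such $\Phi$ carries the DZ solution of (4) to a solution for $(P_1,P_2)$. So that solution exists, and by Lemma 6 it does not depend on $\Phi$.

*Uniqueness.* Suppose two such transformations first differ by a term $\varepsilon^mX$, where $m\geq2$. They act in the same way on all the flows, so $X$ commutes with every $Z^0_{\alpha,p}$. By Lemma 4, $X=0$.

*Polynomiality.* Suppose the truncation $\Phi'$ of $\Phi$ below $\varepsilon^m$ has coefficients in $\mathcal A(R)$. Write $\Phi'^{-1}\Phi=\mathrm{id}+\varepsilon^mX+\cdots$. By Lemmas 5 and 6, this transformation relates two hierarchies with coefficients in $\mathcal A(R)$. Their $\varepsilon^m$ terms differ by $[Z^0_{\alpha,p},X]$. By Lemma 4, $X$ has components in $\mathcal A(R)$. Induction on $m$ shows that $\Phi$ is polynomial. In particular it is defined on all of $M$. ∎

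The flow of $E$ rescales the two pencils in the same way. By uniqueness it commutes with $\Phi$, so **$\Phi$ preserves degrees**. Since $\chi\ne0$, every eigenfunction of $E$ in $R$ lies in $\mathbb C[T,Q]$. Thus the undifferentiated variable $w^\omega$ enters the corrections in $\Phi$ only through $e^{w^\omega}$.

## 7. The stationary Hamiltonians

By Lemma 1(3), $T_j=L_j+G_j$, where $G_j$ is a polynomial in the shifts of $Q$, $Y_o^{\pm1}$ and the $L_k$ with $k\ne o$. Each monomial of $G_j$ contains $Q$ and has degree $d_j\le1$. So its total exponent in the shifts of $Y_o$ is at most $0$.

Substitute $Y_o=\lambda+V$. Then each $G_j$ becomes a power series in $1/\lambda$. Consider the change of variables
$$\Psi:\qquad T_j=L_j+G_j\quad(j\ne o),\qquad T_o=V+G_o ,$$
in which the character at $o$ is now $T_o+\lambda$. At $\lambda=\infty$, $G_j$ involves only $Q$ and those $L_k$ with $d_k<d_j$. So $\Psi$ is triangular there, and it can be inverted order by order in $1/\lambda$. This gives $V(\lambda)\in\mathcal T[[\lambda^{-1}]]$.

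Define $h_p\in\mathcal T$ by
$$\log\Big(1+\frac{V(\lambda)}\lambda\Big)=\sum_{p\ge-1}(-1)^{p+1}(p+1)!\;h_p\,\lambda^{-p-2}. \tag{10}$$
Then $\deg h_p=p+2$. Since $V(\lambda)=T_o$ at $Q=0$,
$$h_p\equiv\frac{T_o^{p+2}}{(p+2)!}\pmod Q. \tag{11}$$

**Proof of (C).** We show that $H_{\omega,p}=\int h_p\,dx$.

The bracket $P'$ of the fields $L_j$ ($j\ne o$), $Y_o$ and $u$ is obtained from (6) by setting $Q=0$. By (3), $\int\log Y_o\,dx$ is a Casimir of $P'$. The map $\Psi$ takes $P'$ to $P_2+\lambda P_1$. So the integral of (10) is a Casimir of $P_2+\lambda P_1$. Comparing powers of $\lambda$ gives
$$P_1\,\delta\!\int h_{-1}\,dx=0,\qquad (p+1)\,P_1\,\delta\!\int h_p\,dx=P_2\,\delta\!\int h_{p-1}\,dx .$$
This is (4) for $\alpha=\omega$.

A Casimir of $P_1$ is determined by its leading density, which is an affine function of $v$. For $h_{-1}$ this function has degree $1$, and its $T_o$-derivative is $1$. So it equals $v^{\mathbf 1}=\theta_{\omega,0}$.

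For $p\ge0$, the difference $\int h_p\,dx-H_{\omega,p}$ is a Casimir of $P_1$ by induction. Its leading density is affine. It also has degree $p+2\ge2$, because $\theta_{\omega,p+1}$ has this degree by the dimension constraint. Hence it vanishes. ∎

## 8. The tau function

**Proof of (D).** Since $\Phi$ preserves degrees, $u-w^\omega$ has degree $0$. So each of its $\varepsilon$-coefficients is a polynomial in $w^\omega_1,w^\omega_2,\dots$ with constant coefficients. Let
$$\ell=\sum_r\frac{\partial u}{\partial w_r^\omega}\,\partial^r .$$
Compute $\partial u/\partial t^{\alpha,p}$ once from $w^\omega=\varepsilon^2\partial^2F$ and once from (9). This gives an identity of differential polynomials:
$$\ell\,\partial\,\Omega_{\mathbf 1,0;\alpha,p}=S\partial\,\frac{\delta H_{\alpha,p}}{\delta T_o}. \tag{12}$$
We will show that $\ell=S^2$.

Work modulo the ideal generated by $e^{w^\omega}$ and by all jets of the twisted variables. This ideal contains $Q$. Since $T_o$ has degree $1$, we have
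$$T_o\equiv N\zeta,\qquad N=1+O(\varepsilon^2),$$
where $N$ is a differential operator whose coefficients are polynomials in the $w^\omega_r$, $r\ge1$.

By (11) and Lemma 5, equation (12) for $\alpha=\omega$ becomes
$$\ell\,\partial S^{-1}(\zeta^{p+1})=S\partial\big((N\zeta)^{p+1}\big).$$
The case $p=0$ is the operator identity
$$\ell\,\partial S^{-1}=S\partial N .$$
Substituting it into the case $p=1$ gives
$$N(\zeta^2)=(N\zeta)^2 .$$
Moreover $\int h_{-1}\,dx=H_{\omega,-1}=\int w^{\mathbf 1}dx=\int\zeta\,dx$, and $h_{-1}\equiv N\zeta$. Taking the variational derivative in $\zeta$ gives $N^\dagger(1)=1$, where $N^\dagger$ is the adjoint.

Suppose $N\ne1$, and let $\varepsilon^mN_m$ be the first nonzero correction, so that $m\ge2$. Then $N_m(\zeta^2)=2\zeta N_m(\zeta)$. This forces $N_m=f\partial$, where $f$ has order $m-1\ge1$. The condition $N^\dagger(1)=1$ gives $\partial f=0$. Hence $f=0$, a contradiction.

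So $N=1$ and $\ell=S^2$. The series $u-S^2w^\omega$ is therefore constant. It contains only terms of positive order, so it is zero. Thus
$$u=S^2\varepsilon^2\partial^2F=F(x+\varepsilon)-2F(x)+F(x-\varepsilon).$$

Equation (12) now says that $S\,\Omega_{\mathbf 1,0;\alpha,p}-\delta H_{\alpha,p}/\delta T_o$ is constant. Its leading term is $\theta_{\alpha,p}-e(\theta_{\alpha,p+1})$, which vanishes by the string equation. Its other terms have positive order. So it is zero. Since
$$S\,\Omega_{\mathbf 1,0;\alpha,p}=\varepsilon(D-D^{-1})\frac{\partial F}{\partial t^{\alpha,p}},$$
the theorem is proved. ∎

## 9. Examples

These examples are not used in the proofs.

**The line $\mathbb P^1$.** Here $T=Y+Q^{[1]}/Y^{[2]}$. Formulas (6) and (8) give the second Toda bracket:
$$\varepsilon\{T,T\}=Q^{[1]}D^2-Q^{[-1]}D^{-2},\qquad \{u,T\}=\Delta\circ T,\qquad\varepsilon\{u,u\}=D^2-D^{-2}.$$

**The line $\mathbb P^1_{2,2,2}$, of type $D_4$.** Write $Y=Y_o$ and $\rho=Q^{[1]}Q^{[-1]}$. For $\{i,j,k\}=\{1,2,3\}$,
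$$L_i=Y_i+\frac{Y^{[1]}}{Y_i^{[2]}},\qquad T_i=L_i+\frac{(QL_jL_k)^{[2]}}{Y^{[3]}}+\frac{\rho^{[3]}L_i^{[4]}}{Y^{[5]}},$$
$$T_o=Y+\frac{(QL_1L_2L_3)^{[1]}}{Y^{[2]}}+\rho^{[2]}\Big(\frac{\sum_iL_i^{[1]}L_i^{[3]}-Y^{[2]}}{Y^{[4]}}+\frac{(QL_1L_2L_3)^{[3]}}{(Y^{[4]})^2}+\frac{\rho^{[4]}}{Y^{[6]}}\Big).$$
At $\lambda=\infty$ we get $L_i=T_i$ and $V=T_o+\rho^{[2]}$. In the variables $(T_1,T_2,T_3,V,u)$, the nonzero entries of $P_1$ are
$$\{u,V\}_1=\{V,u\}_1=\Delta,\qquad\{T_i,T_i\}_1=\varepsilon^{-1}(D^2-D^{-2}).$$
Formula (10) gives
$$H=H_{\omega,0}=\int\Big[\tfrac12V^2+QT_1T_2T_3+\rho\Big(\sum_iT_i^{[1]}T_i^{[-1]}+\rho^{[2]}+V^{[2]}-V\Big)\Big]dx .$$
Put $t=t^{\omega,0}$. By (D), the analogue of the Toda equation $\varepsilon^2F_{tt}=e^u$ is
$$\varepsilon^2F_{tt}=\frac{\delta H}{\delta u}-\varepsilon\,\partial_t\rho^{[-1]} .$$

As a check, keep only the times $x$ and $t^{\omega,p}$. The part of the right side of curve degree two is $\varepsilon(D-D^{-1})\rho$. It gives $\langle\tau_1(\omega)\rangle_{g=1,\,d=2}=\tfrac12$. This is the weighted count of the double cover branched at the three orbifold points and at one further point.
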